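```latex
\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Closure theorems for incompressible transport]
{Closure theorems for incompressible transport and enhanced diffusion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
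We determine, in dimension $d\ge3$, all the effective equations that can be
obtained by homogenizing a scalar carried by steady divergence-free fields.
No periodicity or other structure is assumed. For the transport equation with
bounded velocities, the limits are exactly the kinetic equations generated by
stationary random Lipschitz paths with uniformly distributed position. They
include every linear Boltzmann equation with bounded velocities and a bounded,
balanced scattering kernel. For the advection-diffusion equation with fixed
diffusivity and unrestricted velocities, the limits are exactly the Markov
semigroups, possibly degenerate, that satisfy the energy inequality of the heat
equation. Both characterizations fail in the plane.
\end{abstract}

\maketitle

\section{Introduction}
\label{intro}

A scalar carried by a rapidly varying flow need not obey, in the limit, an
equation of the type it started from. Tartar \cite{Tartar1,Tartar2} showed that
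even shear flows produce memory terms, which raises the problem of describing
the class of all effective equations. For periodic flows the limit can be
computed from a cell problem, but this says little about what a general sequence
of flows can do. Here we solve the problem for steady incompressible flows on
the torus $\T^d=\R^d/\Z^d$, $d\ge3$. We treat the two equations studied by Jabin
and Tzavaras \cite{JT}: pure transport, and transport with diffusion.

In each case a few properties of the equation obviously survive the limit, and
we prove that nothing else does. The reason is that in three dimensions
streamlines can pass one another without meeting. A steady flow can therefore be
laid out as a network of tubes that carries out a prescribed evolution.

The first problem is
\begin{equation}
\label{transport}
\partial_t u_n+a_n(x)\cdot\nabla u_n=0,\qquad u_n(0,x)=u^0(x),
\end{equation}
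where the fields $a_n$ are smooth, divergence free and uniformly bounded.
For $a_n=a(nx)$ the weak limit is $u=\int_{\T^d} f\,dv$, where
\begin{equation}
\label{free}
\partial_t f+\bar a(v)\cdot\nabla_x f=0
\end{equation}
and $\bar a$ is the projection of $a$ on its first integrals; see Brenier
\cite{Brenier2}, E \cite{E}, Hou and Xin \cite{HX}, and
\cite[Theorem 3.1]{JT}. General sequences of shear flows are treated in
\cite{Tartar2,AHZ}. A counterexample in \cite{JT} shows that the two-scale limit
need not be unique once the field depends on the slow variable. We replace the
cell variable $v$ by the whole trajectory $\omega$ of a particle. Every limit of
\eqref{transport} then has the form
\begin{equation}
\label{intropath}
u(t,x)={\mathbb E}\big[\,u^0(\omega(-t))\;\big|\;\omega(0)=x\,\big],
\end{equation}
where $\omega$ is a stationary random path with bounded speed and $\omega(0)$ is
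uniformly distributed. Our first result is the converse: \emph{for $d\ge3$,
every such random path arises from a bounded sequence of steady fields}
(Theorem \ref{hypthm}). In particular one can obtain, in place of \eqref{free},
a linear Boltzmann equation with any bounded, balanced scattering kernel.

Measures on paths were introduced in fluid mechanics by Brenier \cite{Brenier1}.
Their approximation by \emph{time-dependent} incompressible flows is a theorem
of Shnirelman \cite{Shnirelman}; see also \cite{BG}. We borrow from these works
the use of permutations of small cubes. An unsteady field can send different
particles through one point in different directions at different times. A steady
field cannot, so each family of particles needs a tube of its own. These tubes
must fill almost all of space, without being narrowed so much that the speed
becomes unbounded.

The second problem is
\begin{equation}
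\label{advdiff}
\partial_t u_n+a_n(x)\cdot\nabla u_n=\alpha\Delta u_n,\qquad u_n(0,x)=u^0(x),
\end{equation}
with $\alpha>0$ fixed and no bound on the divergence-free fields $a_n$.
For $a_n=n\,a(nx)$, with $a$ of mean zero, the limit is a diffusion equation
whose matrix is at least $\alpha I$; see \cite{MPP,AM,FP} and
\cite[Theorem 5.1]{JT}. For $a_n=n\,a(x)$ it is a diffusion among the first
integrals of $a$ \cite{BHN}. Briane \cite{Briane} found divergence-free drifts
in three dimensions that produce a nonlocal limit. Every limit preserves
positivity and constants, and satisfies
\begin{equation}
\label{energy}
\|u(t)\|_{L^2}^2+2\alpha\int_0^t\|\nabla u(s)\|_{L^2}^2\,ds\le\|u^0\|_{L^2}^2 .
\end{equation}
Our second result is that, \emph{for $d\ge3$, every strongly continuous
semigroup on $L^2$ with these three properties is a limit of \eqref{advdiff}}.
Theorem \ref{diffthm} states this for resolvents, so as to cover degenerate
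limits too. Thus steady stirring can add to molecular diffusion any anisotropic
diffusion, any fractional Laplacian, and any mass-preserving jump process,
reversible or not. We deduce that the stationary states attainable from a given
source are characterized by entropy inequalities (Corollary \ref{states}).

The model for this result is the theorem of Camar-Eddine and Seppecher
\cite{CS}, which completes work of Mosco \cite{Mosco}. It identifies the closure
of the three-dimensional conduction energies with the Dirichlet forms that
vanish on constants. We follow their plan of reducing to jump interactions and
producing these with thin fibres. Their conductivities are arbitrary, and their
operators are symmetric. Here the conductivity is fixed and only a
skew-symmetric term is free. The limit operators need not be symmetric, or even
sectorial, so there is no energy whose $\Gamma$-limit could be taken. Moreover
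we must be able to \emph{subtract} a Laplacian from an abstract generator
without losing positivity. This rests on the fact that, for Markov operators,
\eqref{energy} implies the corresponding inequality for every convex entropy.

Both theorems are false for $d=2$. We prove this, but we do not determine the
two closures in the plane. Nor do we find the best constant relating the speed
of the fields in \eqref{transport} to the speed of the limiting paths.

Section \ref{compact} defines the two classes of limits and gives the compactness
statements, which are elementary. Section \ref{hyp} treats \eqref{transport} and
Section \ref{diff} treats \eqref{advdiff}; each ends with the planar obstruction.
Appendix I contains a lemma on permutations of cubes, and Appendix II proves the
entropy inequality.

\section{Kinetic decomposition and compactness}
\label{compact}

We write $\cA$ for the set of $C^\infty$ divergence-free vector fields on $\T^d$.
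Functions are real valued, and $\|\cdot\|$ is the norm of $L^2=L^2(\T^d)$.
The bracket $\la\cdot,\cdot\ra$ denotes the scalar product of $L^2$ or the
duality of $H^{-1}$ and $H^1$.

\subsection{Measures on paths}
For $V>0$ let $\Omega_V$ be the set of $V$-Lipschitz maps $\omega:\R\to\T^d$.
With locally uniform convergence it is a compact metrizable space. Let $\cP_V$
be the set of probability measures $\pi$ on $\Omega_V$ such that
\begin{gather}
\text{$\pi$ is invariant under the shifts $\omega\mapsto\omega(s+\cdot)$,
$s\in\R$,}
\tag{h$_{st}$}\label{hst}\\
\text{the law of $\omega(0)$ under $\pi$ is Lebesgue measure.}
\tag{h$_{inc}$}\label{hinc}
\end{gather}
Each $\pi\in\cP_V$ defines contractions $S^\pi(t)$ of $L^2$ by
\begin{equation}
\label{defS}
\la S^\pi(t)u^0,\varphi\ra=\int u^0(\omega(-t))\,\varphi(\omega(0))\,d\pi(\omega),
\end{equation}
which is \eqref{intropath}. The function $f(t,\omega)=u^0(\omega(-t))$ solves the
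kinetic equation $\partial_tf+Df=0$, where $D$ generates the shift on $L^2(\pi)$,
and $S^\pi(t)u^0$ is its average over the paths through a given point.

A field $a\in\cA$ with $|a|\le V$ and flow $X_t$ defines $\pi^a\in\cP_V$, the law
of $t\mapsto X_t(x)$ for $x$ uniform in $\T^d$. The solution of
\eqref{transport} is $S^{\pi^{a_n}}(t)u^0$.

\begin{proposition}
\label{prop1}
Let $a_n\in\cA$ with $|a_n|\le V$. Along a subsequence, $\pi^{a_n}$ converges
weakly to some $\pi\in\cP_V$. Along any such subsequence the solutions of
\eqref{transport} satisfy $u_n(t)\rightharpoonup S^\pi(t)u^0$ in $L^2$, for all
$t\in\R$ and $u^0\in L^2$.
\end{proposition}

\begin{proof}
The space $\Omega_V$ is compact, and \eqref{hst}, \eqref{hinc} are closed
conditions. We pass to the limit in \eqref{defS} for continuous $u^0,\varphi$,
and conclude by density.
\end{proof}

\noindent{\sc Examples.}
1. Equation \eqref{free} corresponds to the straight paths
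$\omega(t)=x+t\bar a(v)$, with $x$ and $v$ independent and uniform in $\T^d$.

2. Let $\nu$ be a probability measure on $\{|v|\le V\}$. Let $k(x,v,v')\ge0$ be
bounded, measurable and balanced, that is,
$\int k(x,v,v')\,d\nu(v')=\int k(x,v',v)\,d\nu(v')$. Consider a particle whose
velocity jumps from $v'$ to $v$ at the rate $k(x,v,v')\,d\nu(v)$. The measure
$dx\,d\nu$ is invariant, so the stationary position process has a law
$\pi\in\cP_V$. Here $S^\pi(t)u^0=\int f\,d\nu$ for $t\ge0$, where
\begin{equation}
\label{boltzmann}
\partial_tf+v\cdot\nabla_xf=\int k(x,v,v')\big(f(v')-f(v)\big)\,d\nu(v'),
\qquad f(0,x,v)=u^0(x).
\end{equation}

\subsection{Resolvents}
A bounded operator $P$ on $L^2$ is \emph{bistochastic} if it preserves positivity
and $P1=P^*1=1$. Such an operator is a contraction. Conversely, a contraction
that fixes $1$ has an adjoint that fixes $1$, so it is bistochastic if it
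preserves positivity.

Let $\cM_\alpha$ be the set of families $R=(R_\lambda)_{\lambda>0}$ of bounded
operators on $L^2$ such that, for all $\lambda,\mu>0$ and $f\in L^2$,
\begin{gather}
R_\lambda-R_\mu=(\mu-\lambda)R_\lambda R_\mu,
\tag{h$_r$}\label{hr}\\
R_\lambda f\ge0\ \text{ if } f\ge0,\qquad \lambda R_\lambda1=1,
\tag{h$_m$}\label{hm}\\
u=R_\lambda f\in H^1\quad\text{and}\quad
\lambda\|u\|^2+\alpha\|\nabla u\|^2\le\la f,u\ra .
\tag{h$_e$}\label{he}
\end{gather}
The operators $\lambda R_\lambda$ are then bistochastic. They need not be
injective. For $a\in\cA$, the family
$R^a_\lambda=(\lambda+a\cdot\nabla-\alpha\Delta)^{-1}$ belongs to $\cM_\alpha$.

\begin{proposition}
\label{prop2}
With the distance $\|R_1-R_1'\|_{L^2\to L^2}$, the set $\cM_\alpha$ is a compact
metric space. One has $R^n\to R$ in $\cM_\alpha$ as soon as
$R^n_1f\rightharpoonup R_1f$ for all smooth $f$, and then
$R^n_\lambda\to R_\lambda$ in operator norm for every $\lambda>0$.
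\end{proposition}

\begin{proof}
By \eqref{he}, $R_1$ extends to an operator $H^{-1}\to H^1$ of norm at most
$\max(1,1/\alpha)$. A sequence of such operators has a subsequence that converges
in the weak operator topology. The embeddings $L^2\subset H^{-1}$ and
$H^1\subset L^2$ are compact, so this subsequence converges in norm on $L^2$.
By \eqref{hr},
\[
R_\lambda-R'_\lambda
=\big(I+(1-\lambda)R_\lambda\big)(R_1-R_1')\big(I+(1-\lambda)R'_\lambda\big).
\]
Hence $R_1$ determines $R$, and norm convergence for $\lambda=1$ implies norm
convergence for all $\lambda$. Conditions \eqref{hr} and \eqref{hm} pass to the
limit, and so does \eqref{he}, by lower semicontinuity.
\end{proof}

If $R^{a_n}\to R$, the solutions of \eqref{advdiff} converge weak-$\star$ in
$L^\infty(0,\infty;L^2)$ to the function whose Laplace transform is
$R_\lambda u^0$. Suppose that $R_\lambda=(\lambda-L)^{-1}$, where $L$ generates a
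strongly continuous semigroup. Then $u_n(t)\to e^{tL}u^0$ in $L^2$, uniformly on
bounded time intervals, by the Trotter--Kato theorem. In this case \eqref{hm}
says that $e^{tL}$ preserves positivity and constants. Condition \eqref{he} says
that $\la-Lu,u\ra\ge\alpha\|\nabla u\|^2$ on the domain of $L$, and is equivalent
to \eqref{energy}: integrate in time in one direction, and divide by $t\to0$ and
use lower semicontinuity in the other.

\medskip
\noindent{\sc Examples.}
1. The resolvent of $\dv(A(x)\nabla\,\cdot\,)$ is in $\cM_\alpha$ for any bounded
measurable matrix with $A\xi\cdot\xi\ge\alpha|\xi|^2$.

2. So is the resolvent of $\alpha\Delta+\mu(P-I)$, for $\mu>0$ and $P$
bistochastic. Positivity follows from the Neumann series in $P$.

3. So is the resolvent of $\alpha\Delta-(-\Delta)^s$, $0<s<1$, and more generally
of the sum of $\alpha\Delta$ and the generator of a L\'evy process.

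4. The family $R_\lambda f=\lambda^{-1}\int f$ is a degenerate element of
$\cM_\alpha$. It describes instantaneous mixing.

\section{Homogenization of the transport equation}
\label{hyp}

\subsection{The class of effective equations}
We now establish the converse of Proposition \ref{prop1}.

\begin{theorem}
\label{hypthm}
Let $d\ge3$. There is a constant $C_d$ such that every $\pi\in\cP_V$ is the weak
limit of a sequence $\pi^{a_n}$, with $a_n\in\cA$ and $|a_n|\le C_dV$.
Consequently, the weak limits of the solution operators of \eqref{transport}
along uniformly bounded sequences in $\cA$ are exactly the families $S^\pi(t)$
with $\pi\in\bigcup_{V>0}\cP_V$.
\end{theorem}

\begin{proof}
After rescaling time we may take $V=1$. In this proof $C$ denotes constants that
depend only on $d$. We argue in four steps.

\medskip
\emph{Step 1: Reduction to closed loops.}
Let $T>d$ be an integer. Given $\omega\in\Omega_1$, follow $\omega$ on $[0,T-d]$
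and return to $\omega(0)$ along a shortest geodesic on $[T-d,T]$. This defines a
$1$-Lipschitz, $T$-periodic path $\gamma_\omega$. Let $\omega$ have law $\pi$,
and let $s$ be uniform in $[0,T]$ and independent of $\omega$. Then
$\gamma_\omega(s+\cdot)$ agrees with $\omega(s+\cdot)$ on $[-t_0,t_0]$ with
probability at least $1-(d+2t_0)/T$. By \eqref{hst}, its law tends to $\pi$ as
$T\to\infty$.

Sample $\omega$ independently $K$ times and apply the law of large numbers. We
obtain $1$-Lipschitz, $T$-periodic paths $\gamma_1,\dots,\gamma_K$ such that the
law $\pi'$ of $\gamma_k(s+\cdot)$, for $k$ and $s$ uniform, is as close to $\pi$
as we please.

Fix $0<\eta<1/5$ and a smooth probability density $\rho$ supported in the ball of
radius $\eta$ about $0$. By \eqref{hinc}, if $\pi'$ is close enough to $\pi$ then
\begin{equation}
\label{density}
\Big|\frac1{KT}\sum_{k=1}^K\int_0^T\rho(x-\gamma_k(t))\,dt-1\Big|\le\eta
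\qquad\text{for all }x\in\T^d .
\end{equation}

\medskip
\emph{Step 2: Itineraries in a network.}
Let $N$ be a large even integer, $h=1/N$ and $Z=(\Z/N\Z)^d$. We call $e_d$ the
vertical direction. To $z=(z',z_d)\in Z$ we associate the \emph{door}
\[
h\big(z'+[0,1]^{d-1}\big)\times\{hz_d\}.
\]
If all $d$ coordinates of $z$ have the same parity, we also associate to it the
\emph{room}
\[
h\big(z'+[0,2]^{d-1}\big)\times[hz_d,\,h(z_d+1)].
\]
The rooms tile $\T^d$ like bricks. Each door lies in the floor of one room and in
the ceiling of another. A \emph{link} goes from a door in the floor of a room to
a door in its ceiling, or the other way. Each link has a lower and an upper end.

The vertical links $z\to z\pm e_d$ are always available. For $i<d$ and
$\sigma=\pm1$, exactly one of $z\to z+\sigma e_i\pm e_d$ is a link: the upward
one if $\min(z_i,z_i+\sigma)\equiv z_d\pmod2$, and the downward one otherwise.
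After this oblique link, the same displacement is available again. For each
$\xi\in\{0,\pm2e_1,\dots,\pm2e_d\}$ we define a \emph{move} from $z$ to $z+\xi$,
made of four links:
\begin{itemize}
\item for $\xi=0$, go up twice and down twice;
\item for $\xi=2\sigma e_d$, take three vertical links in the direction $\sigma$
and one back;
\item for $\xi=2\sigma e_i$ with $i<d$, take the oblique link twice and return to
the initial height by two vertical links.
\end{itemize}
Write the lower ends of the four links as $z+o_j(z)$, $1\le j\le4$. For given
$\xi$, the offsets $o_j(z)$ depend only on $z$ modulo $2$. They can be numbered so
that their classes modulo $2$ do not depend on $z$ at all. This is clear in the
first two cases. In the third, the classes are $0,\,0,\,e_d,\,e_i+e_d$, whether the
oblique links go up or down. It follows that
\begin{equation}
\label{bijection}
z\mapsto z+o_j(z)\ \text{ is a bijection of $Z$, for each $j$.}
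\end{equation}
The same statements hold for the upper ends.

The points $2\lfloor\gamma_k(2hn)/(2h)\rfloor\in Z$, $n\in\Z$, form a sequence of
period $TN/2$. Consecutive points differ by $0$ or $\pm2$ in each coordinate.
Translate this sequence by $y\in Z$, and join consecutive points by $d$ moves,
one for each coordinate in turn. We obtain a closed \emph{itinerary} $(k,y)$ with
$L=2dTN$ links. Put $\tau=h/(2d)=T/L$. The $n$-th link of the itinerary lies
within distance $Ch$ of $hy+\gamma_k(n\tau)$.

Let $s$ now denote a large even integer, and put
\[
M=s^{d-1},\qquad A=\frac{(1-3\eta)M}{KL}.
\]
We take $\lfloor A\rho(hy)\rfloor$ copies of each itinerary $(k,y)$. Let $n(z)$ be
the number of links, in all these copies, whose lower end is the door $z$.
By \eqref{bijection}, each $k$, each of the $L/4$ moves and each $j$ contribute
to $n(z)$ through exactly one value of $y$. This value satisfies
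$|hy-(hz-\gamma_k(t))|\le Ch$ during the time interval of length $4\tau$ allotted
to the move. Therefore
\[
\Big|\frac{n(z)}{AKL}-\frac1{KT}\sum_k\int_0^T\rho(hz-\gamma_k(t))\,dt\Big|
\le Ch\|\nabla\rho\|_\infty+\frac1A .
\]
The right side is at most $\eta$ if first $N$, and then $s$, is large. With
\eqref{density} this gives
\begin{equation}
\label{count}
(1-5\eta)M\le n(z)\le M\qquad\text{for all }z\in Z .
\end{equation}
The same bounds hold for the number of upper ends at $z$.

\medskip
\emph{Step 3: Construction of the field.}
Divide each door into $M$ cubes of side $w=h/s$, called \emph{ports}, and group
them into $M/2$ pairs adjacent in the $x_1$ direction. A visit of an itinerary to
a door is of one of three kinds. It is a \emph{passage} if the two adjoining
links lie in different rooms. Otherwise it is a \emph{turn}, above or below the
door. Let $n_0,n_+,n_-$ be the numbers of visits of these three kinds. The upper
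bounds of Step 2 say that $n_0+2n_\pm\le M$.

Reserve $\max(n_+,n_-)$ pairs of ports. Give distinct reserved pairs to the turns
above the door, and distinct reserved pairs to the turns below it. The two links
of a turn use the two ports of its pair. Give each passage one of the remaining
ports. In every room the links now define an injection from some ports of the
floor to the ports of the ceiling. Extend it to a bijection.

The \emph{core} of a room is what remains after removing a layer of thickness $w$
at the floor and another at the ceiling. Since $d-1\ge2$, we can apply Lemma
\ref{routing}, with $x_d$ as the time variable. After rescaling, it gives a
horizontal field $b$ in the core, with $|b|\le C$. It also divides the core into
tubes of integral curves of $(b,1)$, which join the ports according to our
bijection. Each tube has volume $w^{d-1}(h-2w)$. We define $a$ as follows.
\begin{itemize}
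\item In the tube of an upward link, $a=2d\,(b,1)$. In the tube of a downward
link, $a=-2d\,(b,1)$.
\item In the two layers adjoining the port of a passage, $a=\pm2d\,e_d$, according
to the direction of the passage.
\item For a turn, consider the part of the layer that adjoins its pair of ports,
on the side of the turn. Use coordinates $(x_1,r)\in[-w,w]\times[0,w]$, where $r$
is the distance to the core. Put $a=\pm2d\,\nabla^\perp\max(|x_1|,r)$ in this
plane, with the sign that leads from the incoming link to the outgoing one.
\item Everywhere else, $a=0$.
\end{itemize}
The normal components agree across all interfaces. Thus $a$ is divergence free and
of bounded variation, and $|a|\le C_d$. Its integral curves are defined for almost
every starting point. They preserve area from port to port, so they form a flow
$X_t$ that preserves Lebesgue measure. A particle in the tube of a link follows
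the itinerary of that link forever. It spends the time $(h-2w)/(2d)$ in each core
and at most $4w/(2d)$ between two cores. Each link therefore takes the time
$\tau(1+O(1/s))$.

\medskip
\emph{Step 4: Conclusion.}
By the lower bound in \eqref{count}, the tubes of the links have total volume at
least $(1-5\eta)(1-2/s)$. Choose $x$ uniformly in their union, and suppose that it
lies in the $n$-th link of a copy of $(k,y)$. All the tubes have the same volume,
so $(k,n)$ is uniformly distributed and independent of $y$. Moreover
\begin{equation}
\label{shadow}
|X_t(x)-hy-\gamma_k(n\tau+t)|\le C\big(h+|t|/s\big),\qquad t\in\R,
\end{equation}
and $|hy|\le\eta$. Hence $\pi^a$ and $\pi'$ can be coupled so that, with
probability at least $1-5\eta-2/s$, the two paths stay within
$\eta+C(h+|t|/s)$ of each other. Let $s\to\infty$, $N\to\infty$, $\pi'\to\pi$ and
$\eta\to0$, in this order. Then $\pi^a\to\pi$.

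It remains to make $a$ smooth. We use the theorem of Ambrosio \cite{Ambrosio}:
a bounded divergence-free field of bounded variation has a unique measure
preserving flow, and the flows of its mollifications converge to that flow in
measure, uniformly on bounded time intervals. The mollified fields belong to $\cA$
and are bounded by $C_d$. A diagonal sequence has the required properties, and the
last assertion follows from Proposition \ref{prop1}.
\end{proof}

\begin{remark}
If $\pi$ is invariant under the translations of $\T^d$, one can take
$a_n(x)=A_n(x/\eps_n)$ with $A_n\in\cA$, $|A_n|\le C_dV$ and $\eps_n\to0$.
Indeed, run the proof with $\rho\equiv1$. The family of itineraries is then
invariant under translation by $2\Z^d$, and the choices of Step 3 can be made
$2h$-periodic. In \eqref{shadow} the shift $hy$ is uniform on the grid, which
does not change the limit. So a fixed periodic profile leads to the free
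transport \eqref{free}, while bounded profiles that vary with $n$ can lead to
\eqref{boltzmann} with any admissible kernel $k(v,v')$.
\end{remark}

\subsection{The planar case: A counterexample}
In the plane, even two crossing beams cannot be produced.

\begin{proposition}
Let $d=2$. There is no uniformly bounded sequence $a_n\in\cA$ such that, for all
$t$ and $u^0$,
\[
u_n(t)\rightharpoonup\tfrac12\,u^0(\cdot-te_1)+\tfrac12\,u^0(\cdot-te_2).
\]
\end{proposition}

\begin{proof}
Suppose there is one, and let $\pi$ be a limit point of $\pi^{a_n}$. By
\eqref{defS} and \eqref{hst}, almost surely
$\omega(s+t)-\omega(s)\in\{te_1,te_2\}$ for all rational $s,t$. By continuity,
$\omega$ is a straight path with velocity $e_1$ or $e_2$. By \eqref{defS} again,
each velocity has probability $1/2$, independently of $\omega(0)$. The support of
$\pi$ thus contains $t\mapsto te_1$ and $t\mapsto te_2$.

For large $n$, the field $a_n$ therefore has orbits $\gamma_1,\gamma_2$ with
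$|\gamma_i(t)-te_i|<1/100$ for $|t|\le1/2$. In the plane these must cross:
$\gamma_1(t_1)=\gamma_2(t_2)$ for some $|t_1|,|t_2|\le1/10$. Then
$\gamma_1(t_1+1/4)=\gamma_2(t_2+1/4)$, which contradicts the bounds on
$\gamma_1,\gamma_2$.
\end{proof}

\section{Enhanced diffusion}
\label{diff}

We turn to \eqref{advdiff}. By Proposition \ref{prop2}, all its limits lie in
$\cM_\alpha$. The result of this section is that they fill $\cM_\alpha$.

\begin{theorem}
\label{diffthm}
Let $d\ge3$ and $\alpha>0$. The closure of $\{R^a: a\in\cA\}$ is $\cM_\alpha$.
In particular, let $S(t)$ be a strongly continuous semigroup on $L^2$. There are
fields $a_n\in\cA$ such that the solutions of \eqref{advdiff} satisfy
\[
\sup_{0\le t\le T}\|u_n(t)-S(t)u^0\|\to0\qquad\text{for all $T>0$, $u^0\in L^2$}
\]
if and only if $S(t)$ preserves positivity and constants and satisfies
\eqref{energy}.
\end{theorem}

We first produce bounded jump operators, and then show that these are dense.

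\subsection{Jumps produced by thin pipes}
A thin pipe has small capacity when $d\ge3$. The fluid inside it exchanges little
heat with its surroundings, and delivers at the outlet the temperature of the
inlet. The following proposition makes use of this.

\begin{proposition}
\label{pipes}
Let $d\ge3$, let $\mu>0$ and let $P$ be bistochastic. There are fields
$a_\eps\in\cA$ such that $R^{a_\eps}$ converges in $\cM_\alpha$ to the resolvent
of $\alpha\Delta+\mu(P-I)$.
\end{proposition}

\begin{proof}
In this proof $C$ depends only on $d$, $\alpha$ and $\mu$.

\medskip
\emph{Step 1: The field.}
Let $1/\eps$ be a large integer, and divide $(0,1)^d$ into cubes $Q_i$ of side
$\eps$. Put
\[
\Phi_{ij}=\mu\la P1_{Q_i},1_{Q_j}\ra\ge0,\qquad\text{so that}\qquad
\sum_j\Phi_{ij}=\sum_j\Phi_{ji}=\mu\eps^d .
\]
In each $Q_i$ choose an inlet $p_i$ and an outlet $q_i$, at distance at least
$\eps/4$ from each other and from $\partial Q_i$. Since $d\ge3$, we can arrange
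that no four of all these points are coplanar. Then two of the segments
$\Gamma_{ij}=[p_i,q_j]\subset(0,1)^d$ can meet only at a common endpoint.

Let $\varrho_\delta\ge0$ be a mollifier supported in the ball of radius $\delta$;
the value of $\delta$ will be fixed in Step 2. With $\xi_{ij}=q_j-p_i$, define
\[
\nu_{ij}(x)=\Phi_{ij}\int_0^1\varrho_\delta(x-p_i-s\xi_{ij})\,ds,\qquad
b_{ij}=\nu_{ij}\,\xi_{ij}.
\]
Then $\int\nu_{ij}=\Phi_{ij}$ and
$\dv b_{ij}=\Phi_{ij}\big(\varrho_\delta(\cdot-p_i)-\varrho_\delta(\cdot-q_j)\big)$.

We close the circuit inside each cube. For $p\in Q_i$ define a vector field $E_p$
by
\[
\int E_p\cdot\psi\,dx=\eps^{-d}\int_{Q_i}\int_0^1\psi(p+s(y-p))\cdot(y-p)\,ds\,dy .
\]
It is supported in $\overline Q_i$, and its divergence is the Dirac mass at $p$
minus $\eps^{-d}1_{Q_i}$. The change of variables $x=p+s(y-p)$ gives
$|E_p(x)|\le C|x-p|^{1-d}$. Put
\[
c=\mu\eps^d\,\varrho_\delta*\sum_i(E_{q_i}-E_{p_i}),\qquad
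a_\eps=c+\sum_{i,j}b_{ij}.
\]
Then $a_\eps\in\cA$ and $\|c\|_{L^1}\le C\eps$.

\medskip
\emph{Step 2: A weight for each inlet.}
Let $r_0=\eps^{d/(d-2)}$, the critical radius of \cite{CM}, and $r_1=\eps/8$.
Let $\zeta_i^0$ be equal to $1$ for $|x-p_i|\le r_0$, to $0$ for $|x-p_i|\ge r_1$,
and affine in $\log|x-p_i|$ in between. For small $\eps$ and $\delta<r_0/2$ we have
\begin{equation}
\label{annulus}
|\nabla\zeta_i^0|\le\frac{C}{|\log\eps|\,|x-p_i|},\qquad
|c|\le\frac{C\eps^d}{|x-p_i|^{d-1}}\le\frac{C}{|x-p_i|}
\end{equation}
in the shell $r_0\le|x-p_i|\le r_1$.

We modify $\zeta_i^0$ near $\Gamma=\bigcup_{k,l}\Gamma_{kl}$. Let $g$ be equal to
$1$ on $(-\infty,\eps]$, to $0$ on $[1-\eps,\infty)$, and affine in between. Put
$s_{ij}(x)=(x-p_i)\cdot\xi_{ij}/|\xi_{ij}|^2$. Choose a Lipschitz function
$0\le\zeta_i^1\le1$ such that
\[
\zeta_i^1=g(s_{ij})\ \text{ near }\Gamma_{ij}\ \text{ for all }j,\qquad
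\zeta_i^1=0\ \text{ near }\Gamma_{kl}\ \text{ for all }k\ne i\text{ and all }l .
\]
These prescriptions are compatible, because near a common endpoint of two segments
they give the same constant. The difference $\zeta_i^1-\zeta_i^0$ vanishes near all
the points $p_k,q_k$. On its support, $c$ is therefore bounded uniformly for small
$\delta$.

Since $d\ge3$, the set $\Gamma$ has zero capacity. There are thus Lipschitz
functions $0\le\chi\le1$, equal to $1$ near $\Gamma$, with arbitrarily small $H^1$
norm. Put
\[
\zeta_i=\zeta_i^0+\vartheta_i,\qquad\vartheta_i=\chi\,(\zeta_i^1-\zeta_i^0),
\]
and note that $\zeta_i\ge0$. We choose $\chi$ so that, for all sufficiently small
$\delta$,
\begin{equation}
\label{remainder}
\sum_i\Big(\|\vartheta_i\|_{H^1}+\int|c|\,|\nabla\vartheta_i|\Big)\le\eps .
\end{equation}
Finally we fix $\delta<r_0/2$ so small that \eqref{remainder} holds and, with
$B_{ij}=\{\eps<s_{ij}<1-\eps\}$,
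\begin{equation}
\label{onpipes}
-b_{ij}\cdot\nabla\zeta_i\ge\nu_{ij}1_{B_{ij}},\qquad
b_{kl}\cdot\nabla\zeta_i=0\ \ (k\ne i),\qquad
\int_{B_{ij}^c}\nu_{ij}\le3\eps\,\Phi_{ij}.
\end{equation}
This is possible because $\zeta_i=\zeta_i^1$ near $\Gamma$, and
$\xi_{ij}\cdot\nabla g(s_{ij})=g'(s_{ij})$.

\medskip
\emph{Step 3: Each pipe carries the value at its inlet.}
Let $f$ be smooth with $|f|\le1$, and let $u=u_\eps$ solve
\begin{equation}
\label{steady}
u+a_\eps\cdot\nabla u-\alpha\Delta u=f .
\end{equation}
Then $|u|\le1$ and $\alpha\|\nabla u\|^2\le1$. Let $u_i$ be the mean of $u$ on
$Q_i$. We claim that
\begin{equation}
\label{key}
\sum_{i,j}\int(u-u_i)^2\,\nu_{ij}\le\frac{C}{|\log\eps|}.
\end{equation}
Multiplying \eqref{steady} by $\zeta_i(u-u_i)$ and integrating, we find
\begin{multline*}
\alpha\int\zeta_i|\nabla u|^2-\frac12\int(u-u_i)^2\,a_\eps\cdot\nabla\zeta_i\\
=\int(f-u)(u-u_i)\zeta_i-\alpha\int(u-u_i)\,\nabla u\cdot\nabla\zeta_i .
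\end{multline*}
We drop the first term and use \eqref{onpipes}. This gives
\[
\frac12\sum_j\int_{B_{ij}}(u-u_i)^2\nu_{ij}\le J_i(\zeta_i^0)+J_i(\vartheta_i),
\]
where
\[
J_i(\zeta)=\int\Big(\tfrac12(u-u_i)^2|c|\,|\nabla\zeta|
+\alpha|u-u_i|\,|\nabla u|\,|\nabla\zeta|+2|u-u_i|\,|\zeta|\Big).
\]
By \eqref{remainder}, $\sum_iJ_i(\vartheta_i)\le C\eps$. For $d\ge3$, the
inequalities of Hardy and Poincar\'e give the scale-invariant bound
\[
\int_{Q_i}\frac{(u-u_i)^2}{|x-p_i|^2}\le C\int_{Q_i}|\nabla u|^2 .
\]
Together with \eqref{annulus}, it implies
\[
J_i(\zeta_i^0)\le\frac{C}{|\log\eps|}\int_{Q_i}|\nabla u|^2
+C\eps\int_{Q_i}|\nabla u| .
\]
We sum over $i$. The sets $B_{ij}^c$ contribute at most $12\mu\eps$ to the left
side of \eqref{key}, because $\sum_{i,j}\Phi_{ij}=\mu$. This proves the claim.

\medskip
\emph{Step 4: The limit equation.}
Let $\varphi$ be smooth, with means $\varphi_i$ on the cubes. Then
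\[
\int b_{ij}\cdot\nabla\varphi=\Phi_{ij}\big(\varphi_j-\varphi_i+O(\eps)\big).
\]
We use $\|c\|_{L^1}\le C\eps$, then \eqref{key} and the Cauchy--Schwarz
inequality, and obtain
\begin{align*}
\int u_\eps\,a_\eps\cdot\nabla\varphi
&=\sum_{i,j}\Phi_{ij}\,u_i(\varphi_j-\varphi_i)+o(1)\\
&=\mu\la(P-I)\Pi_\eps u_\eps,\Pi_\eps\varphi\ra+o(1),
\end{align*}
where $\Pi_\eps$ denotes averaging on the cubes. Along a subsequence, $u_\eps$
converges to some $\bar u$ weakly in $H^1$ and strongly in $L^2$. The weak form of
\eqref{steady} yields
\[
\bar u-\alpha\Delta\bar u-\mu(P-I)\bar u=f .
\]
This equation has a unique solution, so the whole family converges. The fields
$a_\eps$ do not depend on $f$, and Proposition \ref{prop2} concludes the proof.
\end{proof}

\subsection{The class of effective equations}
Fix $R\in\cM_\alpha$, extend $R_1$ to $H^{-1}$, and consider the linear relation
\begin{equation}
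\label{graph}
G=\big\{(R_1F,\;F-R_1F):\ F\in H^{-1}\big\}\subset H^1\times H^{-1}.
\end{equation}
When $R$ has a generator $L$, this is the closure of the graph of $-L$. Lemma
\ref{entropy} in Appendix II shows that, for all $(u,g)\in G$ and all convex
$\beta\in C^2(\R)$ with $\beta''$ bounded,
\begin{equation}
\label{ent}
\la g,\beta'(u)\ra\ge\alpha\int\beta''(u)\,|\nabla u|^2 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{diffthm}]
By Proposition \ref{pipes}, it suffices to approximate $R$ by resolvents of
operators $\alpha\Delta+\mu(P-I)$. We remove almost all of $\alpha\Delta$ from the
generator, and take the Yosida approximation of what remains.

\medskip
\emph{Step 1: Subtracting the Laplacian.}
For $\lambda>0$, $0<\theta\le\alpha$ and $f\in H^{-1}$, consider the problem
\begin{equation}
\label{theta}
\lambda u+g+(\alpha-\theta)\Delta u=f,\qquad(u,g)\in G .
\end{equation}
In terms of $F=u+g$ it reads $\Lambda F=f$, where
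$\Lambda=I+(\lambda-1)R_1+(\alpha-\theta)\Delta R_1$ is bounded on $H^{-1}$.
Pairing \eqref{theta} with $u$ and using \eqref{ent} with $\beta(r)=r^2/2$, we get
\begin{equation}
\label{apriori}
\lambda\|u\|^2+\theta\|\nabla u\|^2\le\la f,u\ra .
\end{equation}
This bounds $u$ in $H^1$, and then \eqref{theta} bounds $F$ in $H^{-1}$. So
$\|F\|_{H^{-1}}\le C\|\Lambda F\|_{H^{-1}}$, with $C$ locally uniform in
$(\lambda,\theta)$. Since $\Lambda=I$ for $(\lambda,\theta)=(1,\alpha)$, the method
of continuity shows that $\Lambda$ is always invertible. We write
$u=R^\theta_\lambda f$ for the solution of \eqref{theta}.

\medskip
\emph{Step 2: Positivity is retained.}
Let $0\le f\in L^2$. Choose $\beta$ as in \eqref{ent}, with $\beta'=0$ on
$[0,\infty)$ and $\beta'<0$ on $(-\infty,0)$. Pairing \eqref{theta} with
$\beta'(u)$ gives
\[
\lambda\int u\,\beta'(u)+\theta\int\beta''(u)|\nabla u|^2\le\int f\,\beta'(u)\le0 .
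\]
Hence $u\ge0$. Next, $(1,0)\in G$, so $\lambda R_\lambda^\theta1=1$. By
\eqref{apriori}, $\lambda R^\theta_\lambda$ is a contraction of $L^2$. Therefore
the operators $P_n=nR^\theta_n$ are bistochastic.

\medskip
\emph{Step 3: Conclusion.}
Put $K_n=\big(I-\alpha\Delta+n(I-P_n)\big)^{-1}$. The norm of $K_n$ from $H^{-1}$
to $H^1$ is at most $\max(1,1/\alpha)$. Let $f\in L^2$ and $u=R_1f$. By
\eqref{theta},
\[
u=R_1^\theta F_0,\qquad\text{where }F_0=f+(\alpha-\theta)\Delta u .
\]
Take any $F\in H^1$, and put $v=R_1^\theta F$ and $v_n=v+(F-v)/n\in H^1$. Adding
$(n-1)v$ to both sides of the equation for $v$ shows that
$v=R_n^\theta(nv_n)=P_nv_n$. Thus $n(I-P_n)v_n=F-v$, and
\[
K_n^{-1}v_n=v_n-\alpha\Delta v_n+F-v\ \longrightarrow\ F-\alpha\Delta v
\quad\text{in }H^{-1}.
\]
It follows that, with $C$ independent of $\theta$,
\[
\limsup_{n\to\infty}\|K_nf-u\|_{H^1}
\le\|v-u\|_{H^1}+C\|f-F+\alpha\Delta v\|_{H^{-1}} .
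\]
Now let $F\to F_0$ in $H^{-1}$. Then $v\to u$ in $H^1$, and the right side tends to
$C\theta\|\Delta u\|_{H^{-1}}\le C\theta\|f\|$.

So every limit point in $\cM_\alpha$ of the resolvents of
$\alpha\Delta+n(P_n-I)$ lies within distance $C\theta$ of $R$. Such limit points
exist by Proposition \ref{prop2}, and belong to the closure of
$\{R^a:a\in\cA\}$ by Proposition \ref{pipes}. Letting $\theta\to0$ proves the
first assertion. The second follows from the remarks after Proposition
\ref{prop2}.
\end{proof}

As an application we describe everything that stirring can do to the stationary
state produced by one given source.

\begin{corollary}
\label{states}
Let $d\ge3$, $f\in L^2$ and $u\in H^1$. Then $u$ is a limit in $L^2$ of solutions of
\[
u_n+a_n\cdot\nabla u_n-\alpha\Delta u_n=f,\qquad a_n\in\cA,
\]
if and only if, for every convex $\beta\in C^2(\R)$ with $\beta''$ bounded,
\begin{equation}
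\label{entstate}
\alpha\int\beta''(u)\,|\nabla u|^2\le\int(f-u)\,\beta'(u).
\end{equation}
\end{corollary}

\begin{proof}
Necessity follows from Proposition \ref{prop2} and \eqref{ent}. For sufficiency it
is enough, by Theorem \ref{diffthm}, to find $R\in\cM_\alpha$ with $R_1f=u$. We
use a diffusion that is instantly mixed on each level set of $u$. For
$\phi,\psi\in C^1(\R)$ with bounded derivatives, put
\[
\cE(\phi,\psi)=\int_{\T^d}(f-u)\Big(\int_0^{u(x)}\phi'\psi'\,dr\Big)\,dx .
\]
By \eqref{entstate}, $\cE(\phi,\phi)\ge\alpha\|\nabla\phi(u)\|^2$, and
$\cE(\psi,\psi)\le\cE(\phi,\phi)$ whenever $|\psi'|\le|\phi'|$. Let $H$ be the
Hilbert completion for the quadratic form $\|\phi(u)\|^2+\cE(\phi,\phi)$. The map
$\phi\mapsto\phi(u)$ extends to a bounded operator $j:H\to H^1$. As in \cite{AtE},
for $F\in L^2$ we put $R_\lambda F=j\phi$, where $\phi\in H$ solves
\begin{equation}
\label{lax}
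\lambda\la j\phi,j\psi\ra+\cE(\phi,\psi)=\la F,j\psi\ra\qquad\text{for all }\psi\in H.
\end{equation}
Properties \eqref{hr}, \eqref{he} and $\lambda R_\lambda1=1$ follow directly from
\eqref{lax}.

To check positivity, let $F\ge0$. The solution of \eqref{lax} minimizes
$\lambda\|j\phi\|^2+\cE(\phi,\phi)-2\la F,j\phi\ra$. Take a minimizing sequence of
$C^1$ functions $\phi_k$, and $C^1$ functions $\chi_k\ge0$ with $0\le\chi_k'\le1$
that converge uniformly to the positive part. Then $\chi_k\circ\phi_k$ is also
minimizing, so $R_\lambda F\ge0$. Thus $R\in\cM_\alpha$.

Finally, linear $\beta$ in \eqref{entstate} give $\int(f-u)=0$. Hence $\phi(r)=r$
solves \eqref{lax} for $\lambda=1$ and $F=f$, which means that $R_1f=u$.
\end{proof}

\subsection{The planar case: No jumps}
In two dimensions a function in $H^1$ is controlled uniformly on most circles.
This classical fact is used in \cite{BCD,SSSZ} for related purposes. Here it
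shows that the local maximum principle survives the limit.

\begin{proposition}
Let $d=2$ and $R^{a_n}\to R$ with $a_n\in\cA$. Suppose that $f$ and $u=R_1f$ are
continuous and that $u$ has a strict local maximum at $x_0$. Then
$u(x_0)\le f(x_0)$.
\end{proposition}

\begin{proof}
Suppose that $f(x_0)<u(x_0)$, and write $B_r$ for the disc of radius $r$ about
$x_0$. For small $r$ there is $k<u(x_0)$ such that $f\le k$ in $B_{2r}$ and
$u\le k$ in $B_{2r}\setminus B_r$. Put $u_n=R_1^{a_n}f$. The Sobolev inequality on
circles gives
\[
\int_r^{2r}\|u_n-u\|^2_{L^\infty(\partial B_s)}\,ds
\le C_r\,\|u_n-u\|\,\|u_n-u\|_{H^1}\to0 .
\]
So there are radii $s_n\in(r,2r)$ with $u_n\le k+o(1)$ on $\partial B_{s_n}$.
The maximum principle gives $u_n\le k+o(1)$ in $B_{s_n}$. Hence $u\le k$ in $B_r$,
a contradiction.
\end{proof}

When $R$ has a generator $L$, the conclusion reads $Lu(x_0)\le0$. It fails for
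$L=\alpha\Delta-(-\Delta)^s$: take a smooth $u$ with a strict local maximum at
$x_0$ and much larger values elsewhere. This operator is thus a limit of
\eqref{advdiff} for every $d\ge3$, but not for $d=2$.

\section{Appendix I: Permutations of cubes}

The following lemma was used in Step 3 of the proof of Theorem \ref{hypthm}.
It combines the routing of permutations on a grid \cite{ACG} with the rotation of
a rectangle used, for instance, in \cite{Depauw}. What matters is that the bound
on the speed does not depend on the number of cubes.

\begin{lemma}
\label{routing}
Let $n\ge2$. Divide $[0,1]^n$ into $m^n$ equal cubes, and let $\sigma$ be a
permutation of these cubes. There is a field $b(x,t)$ of bounded variation on
$[0,1]^n\times[0,1]$, with $|b|\le4(2n-1)$, that has a measure preserving flow in
$[0,1]^n$ carrying each cube $Q$ onto $\sigma(Q)$ at time $1$. The set $E_Q$ swept
out by $Q$ in space-time has finite perimeter. The divergence of $1_{E_Q}(b,1)$ is
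the surface measure on $Q\times\{0\}$ minus that on $\sigma(Q)\times\{1\}$.
\end{lemma}

\begin{proof}
Call a \emph{round} a product of disjoint transpositions of adjacent cubes. Any
permutation of a row of $m$ cubes is a product of $m$ rounds, by odd-even
transposition sorting. By K\"onig's edge colouring theorem, any permutation of a
finite product $X\times Y$ is a composition of three permutations. The first and
the third preserve the sets $X\times\{y\}$, and the second preserves the sets
$\{x\}\times Y$. For both facts see \cite{ACG}. By induction on $n$, $\sigma$ is a
product of $(2n-1)m$ rounds.

To realize one transposition, consider the rectangle
$[-1,1]\times[-\frac12,\frac12]$ and the field $\nabla^\perp\psi$ with
$\psi=\max(x_1^2,4x_2^2)$. It is piecewise linear, bounded by $4$ and tangent to
the boundary. The set $\{\psi\le r\}$ has area $2r$, so all orbits have period
$2$. By symmetry the flow at time $1$ is $x\mapsto-x$, which exchanges the two unit
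squares. The flow preserves area and is Lipschitz in $(x,t)$.

Extend this field trivially in the other $n-2$ variables, rescale it to a pair of
cubes of side $1/m$, and allow each round the time $1/((2n-1)m)$. This defines $b$
and gives the bound. The boundary of $E_Q$ is covered by finitely many Lipschitz
images of $n$-dimensional cubes, so $E_Q$ has finite perimeter. Finally,
$1_{E_Q}(b,1)$ is the superposition of the space-time curves issued from $Q$, which
gives its divergence.
\end{proof}

\section{Appendix II: From the energy to all convex entropies}

\begin{lemma}
\label{entropy}
Let $R\in\cM_\alpha$ and let $G$ be given by \eqref{graph}. Then \eqref{ent} holds
for all $(u,g)\in G$ and all convex $\beta\in C^2(\R)$ with $\beta''$ bounded.
\end{lemma}

\begin{proof}
Both sides of \eqref{ent} are continuous on $H^1\times H^{-1}$. We may therefore
assume that $F=u+g$ is bounded, and then $u$ and $g$ are bounded by \eqref{hm}.
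Adding a small multiple of $r^2$ to $\beta$, we may also assume that $\beta''>0$.

For $n\ge1$ put $P_n=nR_n$ and $u_n=u+g/n$. By \eqref{hr}, $P_nu_n=u$, that is,
$g=n(I-P_n)u_n$. The bistochastic operator $P_n$ is represented by a probability
measure $m_n$ on $\T^d\times\T^d$ with Lebesgue marginals:
\[
\la\varphi,P_n\psi\ra=\iint\varphi(x)\psi(y)\,dm_n .
\]
Let $D(r,r')=\beta(r')-\beta(r)-\beta'(r)(r'-r)$. The two marginals of $m_n$ are
equal, so
\begin{equation}
\label{bregman}
\la g,\beta'(u_n)\ra=n\iint D\big(u_n(x),u_n(y)\big)\,dm_n .
\end{equation}

All the $u_n$ take values in one compact interval $I$. Fix $\eta>0$. Put
$\Theta(r)=\int_0^r\sqrt{\beta''}$, and fold this function into
\[
\phi(r)=\dist\big(\Theta(r),\kappa\Z\big),\qquad\kappa>0 .
\]
Then $\phi'^2=\beta''$ except at finitely many points of $I$, and
$|\phi(r')-\phi(r)|$ is at most $\min(\kappa,|\Theta(r')-\Theta(r)|)$. We claim
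that, for small $\kappa$,
\begin{equation}
\label{fold}
\tfrac12\big(\phi(r')-\phi(r)\big)^2\le(1+\eta)\,D(r,r')\qquad\text{for all }r,r'\in I.
\end{equation}
Indeed, $\beta''$ is positive and uniformly continuous on $I$. So there is $\ell>0$
such that \eqref{fold} holds, even with $\Theta$ in place of $\phi$, whenever
$|r-r'|\le\ell$. For $|r-r'|\ge\ell$, the function $D$ has a positive lower bound,
and it suffices to take $\kappa$ small.

Let $w_n=\phi(u_n)$ and $z_n=P_nw_n$. By \eqref{bregman} and \eqref{fold},
\[
(1+\eta)\la g,\beta'(u_n)\ra\ge\frac n2\iint\big(w_n(y)-w_n(x)\big)^2dm_n
=n\la w_n-z_n,w_n\ra .
\]
Condition \eqref{he}, with $\lambda=n$ and $f=nw_n$, says that
$n\la w_n-z_n,z_n\ra\ge\alpha\|\nabla z_n\|^2$. Therefore
\[
(1+\eta)\la g,\beta'(u_n)\ra\ge n\|w_n-z_n\|^2+\alpha\|\nabla z_n\|^2 .
\]
The left side converges as $n\to\infty$. Hence $z_n-w_n\to0$ and $z_n\to\phi(u)$ in
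$L^2$. By lower semicontinuity,
\[
(1+\eta)\la g,\beta'(u)\ra\ge\alpha\|\nabla\phi(u)\|^2
=\alpha\int\beta''(u)\,|\nabla u|^2 .
\]
Letting $\eta\to0$ completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACG} Alon, N., Chung, F.R.K. and Graham, R.L., Routing permutations on
graphs via matchings, {\em SIAM J. Discrete Math.} {\bf 7} (1994), 513--530.

\bibitem{Ambrosio} Ambrosio, L., Transport equation and Cauchy problem for $BV$
vector fields, {\em Invent. Math.} {\bf 158} (2004), 227--260.

\bibitem{AHZ} Amirat, Y., Hamdache, K. and Ziani, A., Homog\'en\'eisation
d'\'equations hyperboliques du premier ordre et application aux \'ecoulements
miscibles en milieu poreux, {\em Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}
{\bf 6} (1989), 397--417.

\bibitem{AtE} Arendt, W. and ter Elst, A.F.M., Sectorial forms and degenerate
differential operators, {\em J. Operator Theory} {\bf 67} (2012), 33--72.

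\bibitem{AM} Avellaneda, M. and Majda, A.J., An integral representation and bounds
on the effective diffusivity in passive advection by laminar and turbulent flows,
{\em Comm. Math. Phys.} {\bf 138} (1991), 339--391.

\bibitem{BHN} Berestycki, H., Hamel, F. and Nadirashvili, N., Elliptic eigenvalue
problems with large drift and applications to nonlinear propagation phenomena,
{\em Comm. Math. Phys.} {\bf 253} (2005), 451--480.

\bibitem{Brenier1} Brenier, Y., The least action principle and the related concept
of generalized flows for incompressible perfect fluids,
{\em J. Amer. Math. Soc.} {\bf 2} (1989), 225--255.

\bibitem{Brenier2} Brenier, Y., Remarks on some linear hyperbolic equations with
oscillatory coefficients, in {\em Third International Conference on Hyperbolic
Problems (Uppsala, 1990)}, Studentlitteratur, Lund, 1991, 119--130.

\bibitem{BG} Brenier, Y. and Gangbo, W., $L^p$ approximation of maps by
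diffeomorphisms, {\em Calc. Var. Partial Differential Equations} {\bf 16} (2003),
147--164.

\bibitem{Briane} Briane, M., Homogenization with an oscillating drift: from
$L^2$-bounded to unbounded drifts, 2D compactness results, and 3D nonlocal effects,
{\em Ann. Mat. Pura Appl.} {\bf 192} (2013), 853--878.

\bibitem{BCD} Briane, M. and Casado-D\'{\i}az, J., Asymptotic behaviour of
equicoercive diffusion energies in dimension two,
{\em Calc. Var. Partial Differential Equations} {\bf 29} (2007), 455--479.

\bibitem{CS} Camar-Eddine, M. and Seppecher, P., Closure of the set of diffusion
functionals with respect to the Mosco-convergence,
{\em Math. Models Methods Appl. Sci.} {\bf 12} (2002), 1153--1176.

\bibitem{CM} Cioranescu, D. and Murat, F., Un terme \'etrange venu d'ailleurs, in
{\em Nonlinear Partial Differential Equations and their Applications, Coll\`ege de
France Seminar}, Vol. II, Pitman, Boston, 1982, 98--138.

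\bibitem{Depauw} Depauw, N., Non unicit\'e des solutions born\'ees pour un champ de
vecteurs BV en dehors d'un hyperplan, {\em C. R. Math. Acad. Sci. Paris} {\bf 337}
(2003), 249--252.

\bibitem{E} E, W., Homogenization of linear and nonlinear transport equations,
{\em Comm. Pure Appl. Math.} {\bf 45} (1992), 301--326.

\bibitem{FP} Fannjiang, A. and Papanicolaou, G., Convection enhanced diffusion for
periodic flows, {\em SIAM J. Appl. Math.} {\bf 54} (1994), 333--408.

\bib
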